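# A sharp frequency criterion for uniform convergence in the multiplicative ergodic theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\eta(n)$ be the smallest frequency of a word of length $n$ in a minimal subshift. Damanik and Lenz proved that $\limsup n\eta(n)>0$ implies uniformity of all locally constant $\mathrm{SL}(2,\mathbb R)$ cocycles. We show that $\sum n\eta(n)^2=\infty$ suffices, for all Hölder cocycles, in every dimension and for all Lyapunov exponents. We also show that this threshold is sharp. For Schrödinger cocycles we need no frequency bound: unique ergodicity and a mild subexponential bound on complexity give uniformity outside a set of energies of Hausdorff dimension zero. As an application, every minimal aperiodic subshift of linear complexity has Cantor spectrum of zero measure.

## 1. Introduction

Let $\Omega\subset\mathcal A^{\mathbb Z}$ be a subshift over a finite alphabet, with more than one point and with shift $T$. Let $p(n)$ be the number of its words of length $n$. For an invariant probability measure $\nu$, let $\eta(n)=\eta_\nu(n)$ be the smallest measure of the cylinder of such a word. Then $\eta$ is nonincreasing and $p(n)\eta(n)\le1$.

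A map $A$ on $\Omega$ is *Hölder* if there are $C$ and $0<\theta<1$ such that $\|A(\omega)-A(\omega')\|\le C\theta^m$ whenever $\omega,\omega'$ agree on $[-m,m]$. Locally constant maps are Hölder. For $A:\Omega\to \mathrm{GL}(d,\mathbb C)$ put
$$A_n(\omega)=A(T^{n-1}\omega)\cdots A(\omega).$$
We call $A$ *uniform* if $\frac1n\log\|A_n\|$ converges uniformly on $\Omega$ to a constant. We call it *fully uniform* if the same holds for each $\frac1n\log s_i(A_n)$, where $s_1\ge\dots\ge s_d$ are the singular values.

### Previous results

Boshernitzan [3] showed that a minimal subshift is uniquely ergodic if
$$\limsup_{n\to\infty} n\,\eta(n)>0. \tag{B}$$
The main theorem of Damanik and Lenz [6] states that (B) implies uniformity of every locally constant $\mathrm{SL}(2,\mathbb R)$ cocycle. They later obtained uniformity of generic continuous $\mathrm{SL}(2,\mathbb R)$ cocycles under (B) [7].

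Beyond (B), Liu and Qu [16] treated Schrödinger cocycles over simple Toeplitz subshifts. Grigorchuk, Lenz, Nagnibeda and Sell [10] treated all locally constant $\mathrm{SL}(2,\mathbb R)$ cocycles under a structural "leading sequence condition" (LSC). Both (B) and (LSC) force $\liminf p(n)/n<\infty$.

By a theorem of Lenz [14], these results yield zero-measure spectrum for the associated aperiodic Schrödinger operators. This covers almost all circle maps, Arnoux–Rauzy subshifts and interval exchanges [6], although (B) fails for some members of these families. Chaika, Damanik, Fillman and Gohlke [4] verified (B) for special codings of almost every translation of $\mathbb T^2$, and left higher dimensions open. Under polynomial complexity and transitivity assumptions, Avila, Damanik and Zhang [1] proved the weaker conclusion that the density of states is singular. They also found a minimal aperiodic subshift whose spectrum has positive measure.

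### New results

Write $\operatorname{osc}G=\max G-\min G$ and define
$$\rho(n)=\sup_G\frac{(\operatorname{osc}G)^2}{\int|G\circ T-G|^2\,d\nu}\in(0,\infty],$$
where $G$ ranges over nonconstant real functions of $n$ consecutive coordinates. The function $\rho$ is nondecreasing. It is the effective-resistance diameter of the $n$-th Rauzy graph when word frequencies are used as conductances.

**Theorem A.** *Let $\nu$ be an invariant probability measure on a minimal subshift $\Omega$. Each of the following statements implies the next.*

1. *Condition (B) holds.*
2. $\sum_n n\,\eta(n)^2=\infty$.
3. $\sum_n n\,\eta(n)/p(n)=\infty$.
4. $\sum_n n/\rho(n)=\infty$.
5. *$\Omega$ is uniquely ergodic and, for every $d$, every Hölder map $A:\Omega\to\mathrm{GL}(d,\mathbb C)$ is fully uniform.*

For example, $\eta(n)\ge c/(n\sqrt{\log n})$ suffices. If $p(n)=O(n)$, then $\sum\eta(n)=\infty$ suffices. Section 4 gives a subshift satisfying statement 2 with $p(n)/n\to\infty$, so that neither (B) nor (LSC) applies. We do not claim that (LSC) implies statement 4. "Hölder" cannot be replaced by "continuous", because Herman's non-uniform cocycles over rotations [11] lift to Sturmian subshifts.

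Statement 2 is optimal, even for the cocycles considered in [6].

**Theorem B.** *Let $\psi:\mathbb N\to(0,\infty)$ be nonincreasing with $\sum\psi(n)^2/n<\infty$. There is a minimal uniquely ergodic subshift with $n\eta(n)\ge\psi(n)$ for all large $n$ that carries a non-uniform locally constant $\mathrm{SL}(2,\mathbb R)$ cocycle.*

Thus, for nonincreasing $\psi$, the bound $n\eta(n)\ge\psi(n)$ for large $n$ forces uniformity **if and only if** $\sum\psi(n)^2/n=\infty$.

For $V:\Omega\to\mathbb R$ and $E\in\mathbb R$, put
$$(H_\omega u)(j)=u(j+1)+u(j-1)+V(T^j\omega)u(j),\qquad S^E(\omega)=\begin{pmatrix}E-V(\omega)&-1\\1&0\end{pmatrix}.$$
For an invariant probability measure $\mu$, let $L_\mu(E)=\lim\frac1n\int\log\|S^E_n\|\,d\mu$ and $Z_\mu=\{E:L_\mu(E)=0\}$.

**Theorem C.** *Let $V$ be Hölder, and let $\Omega$ be any subshift with*
$$\sum_n \frac{\log p(n)}{n^2}<\infty. \tag{1}$$
*There is a set $\mathcal N\subset\mathbb R$ of Hausdorff dimension zero such that:*

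*(a) if $\Omega$ is uniquely ergodic, then $S^E$ is uniform for every $E\notin\mathcal N$;*

*(b) $\bigcup_\omega\sigma(H_\omega)\subset\mathcal N\cup\bigcup_{\mu\text{ ergodic}}Z_\mu$.*

Condition (1) allows complexity as large as $\exp(n/(\log n)^{1+\varepsilon})$.

**Corollary D.** *Let $\mathcal A\subset\mathbb R$ and $V(\omega)=\omega_0$. If $\Omega$ is minimal and aperiodic, satisfies (1), and has at most countably many ergodic measures, then $\sigma(H_\omega)$ is a Cantor set of Lebesgue measure zero. This applies to:*

*(i) every minimal aperiodic subshift with $p(n)=O(n)$, including all circle maps with irrational rotation number, all Arnoux–Rauzy subshifts, and all interval exchanges satisfying Keane's condition;*

*(ii) every potential $j\mapsto g(x+j\alpha)$, where $x\in\mathbb T^d$, translation by $\alpha$ is minimal on $\mathbb T^d$, and $g$ is a nonconstant finite real linear combination of indicators of boxes $\prod_i[a_i,b_i)$.*

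The functions in (ii) approximate every continuous function uniformly. So (ii) extends the main spectral theorem of [4] to every dimension and every minimal translation.

**Methods and credit.** As in [6], we prove Theorem A by first finding good scales and then using an avalanche principle. The new step is Proposition 1, a second-moment estimate on Rauzy graphs. An analogous divergence criterion for ergodicity of translation flows is due to Treviño [18]. Theorem B uses Walters' idea [19], based on examples of Veech, of building a cocycle from a non-uniquely ergodic two-point extension.

## 2. Proof of Theorem A

### 2.1. The first three implications

The implication $1\Rightarrow2$ follows from
$$\sum_{n/2<m\le n}m\,\eta(m)^2\ge\tfrac14\,(n\eta(n))^2. \tag{2}$$
The implication $2\Rightarrow3$ follows from $p(n)\eta(n)\le1$.

Assume statement 3, so that $\eta(n)>0$ for all $n$. The $n$-th Rauzy graph has the words of length $n$ as vertices. Each word of length $n+1$ is an edge joining its prefix to its suffix. The graph is connected, by minimality.

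Given a function $G$ on the vertices, join a maximum to a minimum by a simple path. This path has fewer than $p(n)$ edges, so Cauchy–Schwarz gives
$$(\operatorname{osc}G)^2\le\frac{p(n)}{\eta(n+1)}\int|G\circ T-G|^2\,d\nu .$$
Hence $\rho(n)\le p(n+1)/\eta(n+1)$, and statement 4 follows.

For the rest of this section assume statement 4. In particular, every $\rho(n)$ is finite.

### 2.2. Good scales

Call a sequence of continuous functions $f_n:\Omega\to\mathbb R$, with $f_0=0$, *admissible* if there are $C>0$ and $K\in\mathbb N$ such that:

- $f_{n+m}\le f_n+f_m\circ T^n$ and $|f_n|\le Cn$;
- $|f_n(\omega)-f_n(\omega')|\le C$ whenever $\omega,\omega'$ agree on $[-Kn,Kn]$.

By Fekete's lemma, $M=\lim\frac1n\max f_n=\inf\frac1n\max f_n$ exists.

**Proposition 1.** *Let $(f_n)$ be admissible, let $\delta>0$, and put $D=\{k:\min f_{2^k}\le(M-\delta)2^k\}$. Then*
$$\sum_{k\in D}\frac{4^k}{\rho(5K2^k)}<\infty .$$

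*Proof.* After adding $Cn$ to $f_n$, we may assume $f_n\ge0$. Let $\|\cdot\|$ be the norm of $L^2(\nu)$ and put $X_k=\|2^{-k}f_{2^k}\|^2$. Fix $k$ and write
$$n=2^k,\qquad a=\frac{f_n}{n},\qquad b=a\circ T^n,\qquad c=\frac{f_{2n}}{2n}.$$
Since $0\le 2c\le a+b$, we have $(a-c)^2+(b-c)^2\le a^2+b^2-2c^2$. Integrating,
$$\|a-c\|^2+\|b-c\|^2\le2(X_k-X_{k+1}).$$
In particular, $X_k$ is nonincreasing. By invariance, $\|c\circ T^n-b\|=\|c-a\|$, so
$$\|c\circ T^n-c\|^2\le4(X_k-X_{k+1}).$$

Choose a function $\tilde c$ of the coordinates in $[-2Kn,2Kn]$ with $|\tilde c-c|\le C/(2n)$, and set
$$G=\sum_{j=0}^{n-1}\tilde c\circ T^{-j}.$$
This function depends on at most $5Kn$ consecutive coordinates, and $G\circ T-G=(\tilde c\circ T^n-\tilde c)\circ T^{1-n}$. Therefore
$$(\operatorname{osc}G)^2\le\rho(5Kn)\,d_k,\qquad d_k:=8(X_k-X_{k+1})+2C^24^{-k}. \tag{3}$$
Note that $\sum_k d_k<\infty$.

Now let $k\in D$. Put $r(n)=\max_{0\le j\le n}(\max f_j-jM)$, so that $r(n)=o(n)$. Choose $\omega$ with $f_n(\omega)\le(M-\delta)n$. For $0\le j<n$,
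$$f_{2n}(T^{-j}\omega)\le f_j(T^{-j}\omega)+f_n(\omega)+f_{n-j}(T^n\omega)\le2nM-\delta n+2r(n).$$
Next choose $\omega'$ with $f_{3n}(T^{-n}\omega')\ge3nM$. For $0\le j<n$,
$$f_{2n}(T^{-j}\omega')\ge f_{3n}(T^{-n}\omega')-f_{n-j}(T^{-n}\omega')-f_j(T^{2n-j}\omega')\ge2nM-2r(n).$$
Dividing by $2n$ and summing over $j$ gives
$$G(\omega')-G(\omega)\ge\delta n/2-2r(n)-C.$$
For large $k$ this is at least $\delta n/3$. By (3), $4^k/\rho(5K2^k)\le9d_k/\delta^2$ for all large $k\in D$. ∎

**Corollary 2.** *Given finitely many admissible sequences, there are $n_i\to\infty$ such that, for each of them, both $f_{n_i}/n_i$ and $f_{2n_i}/(2n_i)$ converge uniformly to its constant $M$.*

*Proof.* Take a common $K$. Since $\rho$ is nondecreasing,
$$\sum_{5K2^k\le n<5K2^{k+1}}\frac n{\rho(n)}\le\frac{50K^24^k}{\rho(5K2^k)}.$$
Thus $\sum_k4^k/\rho(5K2^k)=\infty$. By Proposition 1, for each $\delta>0$ infinitely many $k$ lie outside all the corresponding sets $D$.

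Let $\delta\to0$ and use $\frac1n\max f_n\to M$. This gives uniform convergence along a common sequence $2n_i=2^{k_i}$. Convergence along $n_i$ follows from $f_n\ge f_{2n}-\max f_n$. ∎

The Birkhoff sums of a locally constant real function $\varphi$ are admissible. Corollary 2 therefore shows that $\int\varphi\,d\mu=M$ for every invariant probability measure $\mu$. Hence $\Omega$ is uniquely ergodic.

### 2.3. From good scales to all scales

We use a weak form of the avalanche principle of Goldstein and Schlag [9]; see [8] for higher-dimensional versions. We include a proof.

**Lemma 3.** *Let $0<\gamma\le1$. Let $B_0,\dots,B_{q-1}$ be invertible complex matrices of size at least two with*
$$s_2(B_j)\le\frac{\gamma^2}{16}\|B_j\|,\qquad\|B_{j+1}B_j\|\ge\gamma\|B_{j+1}\|\,\|B_j\|.$$
*Then $\|B_{q-1}\cdots B_0\|\ge(\gamma/4)^q\prod_j\|B_j\|$.*

*Proof.* Normalize $\|B_j\|=1$ and put $\kappa=\gamma^2/16$. The singular value decomposition gives $B_j=u_jv_j^*+R_j$, where $u_j,v_j$ are unit vectors, $\|R_j\|\le\kappa$, and the range of $R_j$ is orthogonal to $u_j$. Then $|v_{j+1}^*u_j|\ge\gamma-2\kappa\ge3\gamma/4$.

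Let $x$ be a unit vector with $t=|v_j^*x|\ge\gamma/4$, and let $y=B_jx$. Since $\kappa\le\gamma t/4$, we have $t\le\|y\|\le2t$ and
$$|v_{j+1}^*y|\ge\tfrac34\gamma t-\kappa\ge\tfrac12\gamma t\ge\tfrac14\gamma\|y\|.$$
Start from $x=v_0$ and iterate. ∎

Let $A$ be Hölder, and let $B$ bound $\|A^{\pm1}\|$. If $\omega,\omega'$ agree on $[-Kn,Kn]$, telescoping gives
$$\|A_n(\omega)-A_n(\omega')\|\le CnB^{n-1}\theta^{(K-1)n}.$$
Also $\|A_n\|\ge B^{-n}$. Taking $K$ large shows that $\log\|A_n\|$ is admissible. Exterior powers of $A$ are Hölder as well. So the sequences
$$f^{(r)}_n=\log\|\wedge^rA_n\|=\sum_{i\le r}\log s_i(A_n),\qquad0\le r\le d,$$
are admissible. Let $M_r$ be their constants and put $\lambda_r=M_r-M_{r-1}$.

Along the scales of Corollary 2, $\frac1n\log s_r(A_n)\to\lambda_r$ uniformly. Thus $\lambda_1\ge\dots\ge\lambda_d$. Full uniformity will follow once we prove, for each $r$,
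$$\liminf_{N\to\infty}\frac1N\min f_N^{(r)}\ge M_r. \tag{4}$$
This is trivial for $r=0$. For $r=d$ it follows from unique ergodicity, applied to $\log|\det A|$.

Suppose $0<r<d$ and $g=\lambda_r-\lambda_{r+1}>0$. Fix $0<\varepsilon<g/10$. For a sufficiently large good scale $n$, the functions $f^{(r)}_n/n$ and $f^{(r)}_{2n}/(2n)$ are everywhere within $\varepsilon$ of $M_r$, and
$$\frac{s_2(\wedge^rA_n)}{s_1(\wedge^rA_n)}=\frac{s_{r+1}(A_n)}{s_r(A_n)}\le e^{-(g-\varepsilon)n}\le\frac{e^{-8\varepsilon n}}{16}.$$
Apply Lemma 3 to $B_j=\wedge^rA_n(T^{jn}\omega)$ with $\gamma=e^{-4\varepsilon n}$. Provided $\varepsilon n\ge\log 4$, it gives
$$f^{(r)}_{qn}(\omega)\ge qn(M_r-6\varepsilon)\qquad\text{for all }q\text{ and }\omega.$$
Adding fewer than $n$ factors changes $f^{(r)}$ by a bounded amount. Since $\varepsilon$ is arbitrary, (4) holds for this $r$.

Finally, let $r_1<r_2$ be consecutive among the indices already treated. Then $r\mapsto M_r$ is affine on $[r_1,r_2]$, while $r\mapsto f^{(r)}_N(\omega)$ is concave. Hence (4) holds for all intermediate $r$. This proves Theorem A. ∎

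## 3. Proof of Theorem B

We construct a subshift $Y$ with a sign symmetry, using substitutions that imitate a reversible random walk on $(-1,1)$. The walk forgets its distance from $0$ but tends to remember its sign. The required subshift is $Y$ modulo the symmetry.

### Step 1. Parameters

Put $a_k=\psi(10^{k-1})$ for $k\ge1$, and $a_0=a_1$. This sequence is nonincreasing and square summable, so $ka_k^2\to0$. Choose $n_j$ with $\sum_ka^2_{\max(k,n_j)}\le2^{-j}$, and set
$$e_k=c\Big(\sum_{j\ge1}a^2_{\max(k,n_j)}\Big)^{1/2}.$$
Then $(e_k)$ is positive, nonincreasing and square summable, and $e_k/a_k\to\infty$. Let $m_r=10^{-6}4^{-r}$, and choose $c>0$ so that $\sum e_k^2\le m_0^2$. The required frequency bound will follow from
$$\eta(n)\ge\tfrac1{80}\,e_k10^{-k}\qquad\text{for }n<10^k, \tag{5}$$
applied with $10^{k-1}\le n<10^k$.

We define $0=k_0<l_0<k_1<l_1<\cdots$ so that $\sum_{k\ge k_r}e_k^2\le m_r^2$. Given $k_r$, choose $l_r>k_r$ so large that
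$$\sum_{k\ge l_r}e_k^2\le m_{r+1}^2,\qquad\frac1{e_{l_r}}+\frac1{e_{k_r}^2}\le\frac{m_r^2}{2e_{l_r}^2}. \tag{6}$$
Put $K_r=\lceil640\,m_r^2/e_{l_r}^2\rceil$ and $k_{r+1}=l_r+K_r$.

For $k_r\le k<k_{r+1}$, set $r(k)=r$ and $\varepsilon_k=e_{\min(k,l_r)}$. The sequence $(\varepsilon_k)$ is nonincreasing, and
$$e_k\le\varepsilon_k\le m_{r(k)},\qquad\sum_{k_r\le k<k_{r+1}}\varepsilon_k^2\le642\,m_r^2. \tag{7}$$

### Step 2. Alphabets

For $x\in[0,1]$ let
$$g_k(x)=\min_{i\le k}\big(\varepsilon_i+(x-m_{r(i)})_+\big).$$
Each $g_k$ is nondecreasing and $1$-Lipschitz, and $g_{k+1}\le g_k$. Moreover, $g_k=\varepsilon_k$ on $[0,m_{r(k)}]$ and $g_k(1)\ge1/2$.

The *positive cells of level $k$* are the maximal dyadic intervals $J=[a,b)\subset[0,1)$ with $|J|\le g_k(a)$. They form a finite partition of $[0,1)$, and level $k+1$ refines level $k$. The dyadic parent $[a',b')$ of a cell $J$ satisfies $g_k(a')<2|J|$. Consequently
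$$|J|\le g_k(x)<4|J|\qquad\text{for all }x\in\overline J. \tag{8}$$
It follows that adjacent cells have length ratio $\frac12$, $1$ or $2$. Every cell has length greater than $\varepsilon_k/4$, and the rightmost cell has length greater than $1/8$.

Let $\mathcal P_k$ consist of the positive cells $J$ and their mirror images $-J$. Up to finitely many points, it partitions $(-1,1)$. We identify functions on $\mathcal P_k$ with step functions.

### Step 3. Substitutions

For $I\in\mathcal P_k$, let $I^-$ be its neighbour across the endpoint nearer to $0$, and let $I^+$ be its other neighbour. For neighbours $I,J$ put
$$n(I,J)=\frac{2\min(|I|,|J|)}{|I|}\in\{1,2\}.$$
Define a word of length $10$ over $\mathcal P_k$ by
$$\tau_k(I)=I\,(I^-I)^{n(I,I^-)}\,(I^+I)^{n(I,I^+)}\,I\cdots I .$$
The $I^+$ factor is omitted for the two outermost cells. The final padding is always nonempty. Thus $\tau_k(I)$ begins and ends with $I$, and contains $IJ$ whenever $J$ is equal or adjacent to $I$. Also $\tau_k(-I)=-\tau_k(I)$, where the sign acts letter by letter.

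Let $Q_k(I,J)$ be the proportion of letters of $\tau_k(I)$ equal to $J$. This stochastic matrix satisfies
$$|I|\,Q_k(I,J)=|J|\,Q_k(J,I),\qquad Q_k(I,I)\ge\tfrac35 .$$
Let $Q_k$ act on $L^2(-1,1)$ by first averaging over cells and then applying the matrix. It is self-adjoint and $0\le Q_k\le1$. It preserves integrals and evenness, and does not increase oscillation.

Define words of length $10^k$ over $\mathcal P_0$ by $W_0(I)=I$ and
$$W_{k+1}(I')=W_k(\tau_k(I))\qquad(I'\in\mathcal P_{k+1},\ I'\subset I\in\mathcal P_k),$$
where $W_k$ is extended to words by concatenation. Let $Y\subset\mathcal P_0^{\mathbb Z}$ consist of the sequences each of whose subwords occurs in some $W_k(I)$. Then $Y=-Y$. Each $W_k(I)$ occurs in the interior of a word of the next level, so it is a word of $Y$.

By downward induction, a word of level $l\ge k$ is a concatenation of words $W_k(I)$ in which consecutive cells are equal or adjacent. Hence:

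$(*)$ For every word $w$ of $Y$ with $|w|\le10^k$, there is $I\in\mathcal P_k$ such that $w$ occurs in $W_{k+1}(I')$ for all $I'\subset I$.

Let $\Omega$ be the image of $Y$ under $y\mapsto\omega$, where $\omega_j$ is the pair $(y_j,y_{j+1})$ modulo simultaneous sign change. Words of $\Omega$ of length $n$ correspond bijectively to pairs $\{w,-w\}$ of words of $Y$ of length $n+1$.

### Step 4. Mixing modulo sign

For $l_r\le k<k_{r+1}$, the objects $g_k$, $\mathcal P_k$ and $Q_k$ do not depend on $k$. Call them $g$, $\mathcal P$ and $Q$, and put $\varepsilon=e_{l_r}$. We claim that
$$\operatorname{osc}(Q^{K_r}\varphi)\le\tfrac{15}{16}\operatorname{osc}\varphi\qquad\text{for even }\varphi\text{ on }\mathcal P. \tag{9}$$

Identifying $I$ with $-I$ gives a birth-and-death chain $\bar Q$ on the positive cells $J_1<\dots<J_N$. Its stationary distribution is $(|J_i|)_i$. Let $b_i$ be the right endpoint of $J_i$. By the standard formula [15, §2.5], the expected time to reach $J_{i+1}$ from $J_i$ is
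$$\frac{|J_1|+\dots+|J_i|}{|J_i|\,\bar Q(J_i,J_{i+1})}\le\frac{10\,b_i}{|J_i|}\le320\int_{J_i}\frac{x\,dx}{g(x)^2}.$$
The last inequality uses $b_i|J_i|\le2\int_{J_i}x\,dx$ and (8).

We have $g(x)\ge\min\{e_{k_r},\,\varepsilon+(x-m_r)_+\}$. By (6), the expected time to reach $J_N$ from any state is therefore at most
$$320\Big(\frac{m_r^2}{2\varepsilon^2}+\frac1\varepsilon+\frac1{e_{k_r}^2}\Big)\le\frac{320\,m_r^2}{\varepsilon^2}\le\frac{K_r}2 .$$
So the chain reaches $J_N$ by time $K_r$ with probability at least $1/2$.

The chain is reversible with nonnegative eigenvalues. Hence $\bar Q^t(J_N,J_N)\ge|J_N|\ge1/8$ for all $t\ge0$. It follows that $\bar Q^{K_r}(J_i,J_N)\ge1/16$ for every $i$, which proves (9).

### Step 5. Frequencies

Fix a word $w$ of $Y$. Let $\varphi_k(I)$ be $10^{-k}$ times the number of occurrences of $w$ or $-w$ in $W_k(I)$. The function $\varphi_k$ is even and takes values in $[0,1]$. Counting occurrences inside blocks and across their junctions gives
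$$Q_k\varphi_k\le\varphi_{k+1}\le Q_k\varphi_k+|w|10^{-k}.$$
Thus $\int\varphi_k$ is nondecreasing. By (9),
$$\operatorname{osc}\varphi_{k_{r+1}}\le\tfrac{15}{16}\operatorname{osc}\varphi_{k_r}+2|w|10^{-k_r}.$$
For every $k\ge k_r$ we also have $\operatorname{osc}\varphi_k\le\operatorname{osc}\varphi_{k_r}+2|w|10^{-k_r}$. Hence $\varphi_k$ converges uniformly to a constant $\varphi_\infty$.

Apart from at most $2\cdot10^k$ letters, every word of $Y$ is a concatenation of words of level $k$. So $\{w,-w\}$ has uniform frequency $\varphi_\infty$. If $|w|\le10^k$, then $(*)$ gives
$$\varphi_\infty\ge\frac12\int_{-1}^1\varphi_{k+1}\ge\frac12\cdot\frac{\varepsilon_k}4\cdot10^{-k-1}.$$
Every word of $\Omega$ therefore has a uniform positive frequency. Thus $\Omega$ is minimal and uniquely ergodic, and (5) holds.

### Step 6. The sign is remembered

Let $\sigma_k(I)$ be the average sign of the letters of $W_k(I)$. Then $\sigma_0=\operatorname{sgn}$ and $\sigma_{k+1}=Q_k\sigma_k$. In this step, norms are those of $L^2(-1,1)$.

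Fix $r$ and let $h(x)=\max(-1,\min(1,x/m_r))$, so that $\|h-\operatorname{sgn}\|\le\sqrt{m_r}$. For $k_r\le k<k_{r+1}$, let $q_k(x,x')$ be the symmetric Markov kernel of $Q_k$.

Suppose $q_k(x,x')>0$ and $h(x)\ne h(x')$. The two points lie in equal or adjacent cells. The two innermost cells have length at most $\varepsilon_k\le m_r$, so one of the points lies in $[-m_r,m_r]$. By (8), its cell has length at most $\varepsilon_k$, and hence $|x-x'|\le3\varepsilon_k$. Therefore
$$\langle h,(1-Q_k)h\rangle=\frac12\iint|h(x)-h(x')|^2q_k(x,x')\,dx\,dx'\le\frac{18\,\varepsilon_k^2}{m_r}.$$

For any $u\in L^2$,
$$\|h-Q_ku\|^2\le\langle h,(1-Q_k)h\rangle+\|h-u\|^2.$$
To see this, write $h-Q_ku=(1-Q_k)h+Q_k(h-u)$ and use convexity of the square in an eigenbasis of $Q_k$. (For projections this is the argument behind Sen's noncommutative union bound [17].)

Iterating and using (7),
$$\|h-\sigma_{k_{r+1}}\|^2\le\|h-\sigma_{k_r}\|^2+18\cdot642\,m_r .$$
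Consequently
$$\|\sigma_{k_{r+1}}-\operatorname{sgn}\|\le\|\sigma_{k_r}-\operatorname{sgn}\|+110\sqrt{m_r}.$$
Summing gives $\|\sigma_{k_r}-\operatorname{sgn}\|\le0.22$. Since $\|\operatorname{sgn}\|=\sqrt2$, we conclude that $\max|\sigma_{k_r}|\ge1/2$ for all $r$.

### Step 7. The cocycle

Let $D=\operatorname{diag}(2,1/2)$ and let $R$ be rotation by $\pi/2$. Put $A(\omega)=D$ if $y_0$ and $y_1$ have the same sign, and $A(\omega)=RD$ otherwise. This depends only on $\omega_0$.

Let $t_j$ be the number of sign changes in $y_0\cdots y_j$. Since $DR=RD^{-1}$, induction gives $A_n(\omega)=R^{t_n}D^{\sum_{j<n}(-1)^{t_j}}$. Thus
$$\log_2\|A_n(\omega)\|=\Big|\sum_{j=0}^{n-1}\operatorname{sgn}y_j\Big|.$$
By Step 6, the maximum of this quantity is at least $n/2$ when $n=10^{k_r}$.

On the other hand, if $I\in\mathcal P_k$ is an innermost cell, then $W_k(I)W_k(-I)$ is a word of $Y$ whose signs sum to zero. So the minimum is $0$ when $n=2\cdot10^k$. Hence $A$ is not uniform. ∎

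## 4. An example beyond (B) and (LSC)

Let $N_k=2+\lfloor k^{1/4}\rfloor$ and $\mathcal A_k=\{1,\dots,N_k\}$. Let $B_k$ be a concatenation of all two-letter words over $\mathcal A_k$. Define $\zeta_k:\mathcal A_{k+1}\to\mathcal A_k^*$ by $\zeta_k(i)=iB_ki$ for $i\le N_k$, and by $\zeta_k(N_k+1)=1B_k2$ if that letter exists. This substitution is injective and has constant length $q_k=2N_k^2+2$.

The words $U_k(i)=\zeta_0\cdots\zeta_{k-1}(i)$, $i\in\mathcal A_k$, are distinct and have a common length $h_k$. Let $\Omega$ be the subshift they generate as $k$ varies.

Every word of $\Omega$ of length at most $h_k$ occurs in every $U_{k+1}(i)$. So $\Omega$ is minimal, and $\eta(h_k)\ge1/(q_kh_k)$ for any invariant probability measure. By (2),
$$\sum_n n\,\eta(n)^2\ge\tfrac14\sum_kq_k^{-2}=\infty,$$
and Theorem A applies.

For $i\le N_k$ and $l\ge k$, the word $U_l(i)$ ends with $U_k(i)$. It can be followed by both $U_l(1)$ and $U_l(2)$, which begin with different letters. For $n\ge h_k$ there are therefore at least $N_k$ words of length $n$ with two right extensions. Thus $p(n+1)-p(n)\ge N_k$, and $p(n)/n\to\infty$. Both (B) and (LSC) fail.

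## 5. Proofs of Theorem C and Corollary D

We use three standard facts; see [5] for an account.

- **Johnson [12].** If $V$ is continuous and $\liminf_n\frac1n\min_\omega\log\|S_n^E(\omega)\|>0$, then $E\notin\sigma(H_\omega)$ for every $\omega$.
- **Kotani [13].** If $\mu$ is ergodic and the potentials take finitely many values and are almost surely not periodic, then $Z_\mu$ has Lebesgue measure zero.
- If $\Omega$ is minimal and $V$ is continuous, then $\sigma(H_\omega)$ is independent of $\omega$ and has no isolated points.

Let $H_\omega^{[a,b]}$ be the restriction of $H_\omega$ to $\ell^2(\{a,\dots,b\})$. Let $\mathcal E_k$ be the set of all eigenvalues of all such restrictions with $\omega\in\Omega$ and at most $2^k$ sites.

The next lemma shows that large cancellation between transfer matrices occurs only near these eigenvalues. It rests on the usual Cramer's-rule formula for Green's functions.

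**Lemma 4.** *Let $k\ge2$, $n=2^{k-1}$ and $\Delta=\operatorname{dist}(E,\mathcal E_k)>0$. For every $\omega$,*
$$\|S^E_n(\omega)\|\,\|S^E_n(T^n\omega)\|\le4(1+\Delta^{-1})\,\|S^E_{2n}(\omega)\|.$$

*Proof.* Put $P_{a,b}=\det(E-H_\omega^{[a,b]})$, with $P_{a,a-1}=1$. Then
$$S_n^E(\omega)=\begin{pmatrix}P_{0,n-1}&-P_{1,n-1}\\P_{0,n-2}&-P_{1,n-2}\end{pmatrix}.$$
The product of an entry of $S^E_n(\omega)$ and an entry of $S^E_n(T^n\omega)$ thus has the form $\pm P_{a,i-1}P_{j+1,b}$, where
$$a\in\{0,1\},\qquad i,j\in\{n-1,n\},\qquad b\in\{2n-2,2n-1\}.$$
Up to sign, $P_{a,b}$ is an entry of $S^E_{2n}(\omega)$.

If $i\le j$, Cramer's rule and self-adjointness give
$$|P_{a,i-1}P_{j+1,b}|=|P_{a,b}|\,\big|(E-H_\omega^{[a,b]})^{-1}(i,j)\big|\le\Delta^{-1}|P_{a,b}|.$$
In the remaining case $(i,j)=(n,n-1)$, use the expansion
$$P_{a,n-1}P_{n,b}=P_{a,b}+P_{a,n-2}P_{n+1,b}$$
and the bound just proved. In all cases the product has absolute value at most $(1+\Delta^{-1})\|S^E_{2n}(\omega)\|$. Finally, the norm of a $2\times2$ matrix is at most twice the largest absolute value of its entries. ∎

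### The exceptional set

Choose one point of $\Omega$ for each word on the window $[-2^k,2^{k+1})$. There are at most $p(2^k)^3$ such words. Consider the eigenvalues of the restrictions to $[0,b]$, $b<2^k$, at these points. There are at most $e^{\ell_k}$ of them, where
$$\ell_k=k\log4+3\log p(2^k).$$
By shift invariance and the Hölder condition, every point of $\mathcal E_k$ is within $C\theta^{2^k}$ of one of these eigenvalues.

By (1) and monotonicity of $p$, we have $\sum2^{-k}\ell_k<\infty$. Choose $t_k>0$ with $t_k/\ell_k\to\infty$ and $\sum2^{-k}t_k<\infty$. Define
$$\mathcal N=\{E:\operatorname{dist}(E,\mathcal E_k)<e^{-t_k}\text{ for infinitely many }k\}.$$
Since $t_k=o(2^k)$, for large $k$ the $e^{-t_k}$-neighbourhood of $\mathcal E_k$ is covered by at most $e^{\ell_k}$ intervals of length $4e^{-t_k}$. For every $s>0$, the series $\sum_ke^{\ell_k-st_k}$ converges. Hence $\mathcal N$ has Hausdorff dimension zero.

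### Approximation by Birkhoff sums

Fix $E\notin\mathcal N$ and put $f_n=\log\|S^E_n\|$. By Lemma 4, for all large $i$,
$$f_{2^i}\ge f_{2^{i-1}}+f_{2^{i-1}}\circ T^{2^{i-1}}-t_i-\log8 .$$
Let $\beta_k=\sum_{i>k}2^{-i}(t_i+\log8)$, so that $\beta_k\to0$. Fix a large $k$ and put $n=2^k$. Iteration gives, for $m\ge k$,
$$f_{2^m}\ge\sum_{0\le j<2^m/n}f_n\circ T^{jn}-2^m\beta_k .$$
Given $q\ge1$, choose $m$ with $qn\le2^m<2qn$. Subadditivity gives $f_{2^m}\le f_{qn}+\sum_{q\le j<2^m/n}f_n\circ T^{jn}$. Therefore
$$0\le\sum_{0\le j<q}f_n\circ T^{jn}-f_{qn}\le2qn\beta_k .$$

Compose this with $T^i$ and average over $0\le i<n$. When $q=\lfloor N/n\rfloor$, the differences $f_{qn}\circ T^i-f_N$ are bounded independently of $N$. With the continuous function $u_k=2^{-k}f_{2^k}$, we obtain
$$\limsup_{N\to\infty}\Big\|\frac{f_N}N-\frac1N\sum_{j=0}^{N-1}u_k\circ T^j\Big\|_\infty\le2\beta_k. \tag{10}$$
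Integrating (10) and using subadditivity, every invariant probability measure $\mu$ satisfies
$$L_\mu(E)\le\int u_k\,d\mu\le L_\mu(E)+2\beta_k. \tag{11}$$

### Proof of Theorem C

(a) Under unique ergodicity, the Birkhoff averages of $u_k$ converge uniformly to $\int u_k\,d\mu$. By (10) and (11),
$$\limsup_{N\to\infty}\|f_N/N-L_\mu(E)\|_\infty\le4\beta_k.$$
Let $k\to\infty$.

(b) Let $E\notin\mathcal N$. By (11), the map $\mu\mapsto L_\mu(E)$ is a uniform limit of continuous affine functions on the compact convex set of invariant probability measures. It therefore attains its minimum $L_*$ at an ergodic measure.

Suppose $E\notin Z_\mu$ for every ergodic $\mu$. Then $L_*>0$. Limits of empirical measures are invariant, so (11) gives
$$\liminf_{N\to\infty}\ \min_\omega\frac1N\sum_{j<N}u_k(T^j\omega)\ge L_* .$$
Choose a large $k$ with $2\beta_k<L_*$. By (10), $\liminf_N\frac1N\min f_N>0$. Johnson's theorem shows that $E\notin\sigma(H_\omega)$ for every $\omega$. ∎

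### Proof of Corollary D

By Theorem C(b) and Kotani's theorem, the spectrum lies in a countable union of null sets. It is compact and has no isolated points, so it is a Cantor set of measure zero.

For (i), a minimal subshift with $p(n)=O(n)$ has finitely many ergodic measures, by Boshernitzan [2].

For (ii), let $\Omega$ be the closure of the set of sequences $(g(x+j\alpha))_{j\in\mathbb Z}$, $x\in\mathbb T^d$. The word read at times $0,\dots,n-1$ is constant on each box of a grid with $O(n)$ cuts in each coordinate. Hence $p(n)=O(n^d)$.

The set of $x$ producing a given word of $\Omega$ is a nonempty finite union of half-open boxes. By uniform equidistribution, the word has a uniform positive frequency. So $\Omega$ is minimal and uniquely ergodic.

If $\Omega$ had period $q$, then $g$ would be invariant under the ergodic translation by $q\alpha$. It would be constant almost everywhere, and hence everywhere, which is excluded. So $\Omega$ is aperiodic, and the first part of the corollary applies. ∎
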